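\documentclass{amsart}

\usepackage{amssymb}
\usepackage[margin=0.9in]{geometry}

\title[Wandering basins of attraction]{Wandering basins of attraction at parabolic fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\def\phi{\varphi}

\begin{document}

\begin{abstract}
We construct polynomial maps of $\C^2$, tangent to the identity at an isolated fixed point, with a wandering Fatou component on which the iterates converge to that point. The construction is local. It also gives wandering components attracted to a fixed point for endomorphisms of $\PP^2$, for polynomial automorphisms of $\C^4$, and for $2$-resonant germs.
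\end{abstract}

\maketitle

\section{introduction}

Let $F$ be a germ of biholomorphism of $\C^d$ fixing the origin. A basic problem of local dynamics is to understand the open sets of orbits that converge to $0$. Having fixed a representative of $F$, we denote by $\B$ the set of points having a neighborhood on which all the iterates $F^j$ are defined and converge uniformly to $0$. We call $\B$ the {\it basin} of the origin. When $F$ is a global map, $\B$ is a union of Fatou components.

In dimension one the answer is complete. If the fixed point is attracting, $\B$ is a neighborhood of it. If it is parabolic, the Leau--Fatou theorem says that every orbit in $\B$ enters one of finitely many periodic petals (see \cite{Mi}). If it is irrationally indifferent, P\'erez-Marco \cite{PM}, answering a question of Dulac and Fatou, proved that $\B$ is empty. So every component of $\B$ is eventually periodic. In higher dimension, the one-dimensional picture still governs germs with one neutral eigenvalue whose other eigenvalues are attracting \cite{Ue, LRT}.

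With two or more neutral eigenvalues, most of the work has been devoted to finding analogues of the petals. For germs tangent to the identity, they were obtained along characteristic directions by \'Ecalle \cite{Ec}, Hakim \cite{Ha} and Vivas \cite{Vi}, and there are flower theorems due to L\'opez-Hernanz and Rosas \cite{LR} and to Morvan \cite{Mo}. For multi-resonant germs they were obtained by Bracci and Zaitsev \cite{BZ}, by Bracci, Raissy and Zaitsev \cite{BRZ}, and by Raissy and Vivas \cite{RV}. These domains need not be simply connected \cite{BRS}, and their orbits need not have a limit direction \cite{AB, Bo}. However, they are all invariant or periodic, and they are all found by inspecting a normal form of the germ.

It is then natural to ask whether basins are always made of such domains. In this paper we show that they are not, even for polynomial maps of $\C^2$.

\begin{defin}\label{def:wandering}
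A component of $\B$ is a {\it wandering basin} if it contains an open set $U$ whose images $F^m(U)$, $m\ge0$, lie in pairwise distinct components of $\B$.
\end{defin}

Polynomial maps of $\C^2$ with wandering Fatou components were discovered by Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR}. Further examples are due to Astorg, Boc Thaler and Peters \cite{ABP} and to Astorg and Boc Thaler \cite{AB}, and, for polynomial automorphisms, to Hahn and Peters \cite{HP} and to Berger and Biebler \cite{BB}. In these examples the wandering orbits do not converge. They come close to a parabolic or a saddle point and then return, infinitely often, to a definite distance from it, and the contraction that makes them stable comes from the global dynamics. We are not aware of an earlier example of a wandering basin for a polynomial map, for an endomorphism of a projective space, or for a germ tangent to the identity.

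To state our results, let $f$, $g$ and $a$ be holomorphic germs in one variable with
\begin{equation}\label{jets}
\begin{gathered}
f(z)=z+z^2+z^3+O(z^4),\qquad g(w)=w-\frac{w^9}{8}+O(w^{17}),\\
a(w)=1+\pi i\,w^4-\frac{\pi^2+1}{2}\,w^8+w^9+O(w^{12}).
\end{gathered}
\end{equation}
The {\it upper horn map} of $f$ is one of its \'Ecalle--Voronin invariants. We recall it in section 2, where we check that it differs from the identity whenever $f$ is a polynomial.

\begin{theorem}\label{main}
Let $f,g,a$ be as in \eqref{jets}, and assume that the upper horn map of $f$ is not the identity. Then every germ of the form
\begin{equation}\label{germ}
F(z,w)=\bigl(a(w)f(z)+O(z^4w^4),\ g(w)\bigr)
\end{equation}
has a wandering basin. The forward orbit of the set $U$ of Definition \ref{def:wandering} can be taken in any given neighborhood of the origin. On $U$ we have $\|F^j\|=O(1/\log j)$, and this rate is attained along a subsequence.
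\end{theorem}

The germ \eqref{germ} is tangent to the identity, and the origin is an isolated fixed point. Since nothing is required away from the origin, the construction gives global examples as well.

\begin{theorem}\label{global}
The following maps have a wandering Fatou component on which the iterates converge to the origin:
\begin{enumerate}
\item every polynomial map of $\C^2$ of the form \eqref{germ}, and in particular the endomorphism of $\PP^2$ given by
$$
F(z,w)=\left(\Bigl(1+\pi i\,w^4-\frac{\pi^2+1}{2}\,w^8+w^9\Bigr)(z+z^2+z^3)+z^{17},\ w-\frac{w^9}{8}+w^{17}\right);
$$
\item some polynomial automorphisms of $\C^4$ fixing the origin.
\end{enumerate}
\end{theorem}

We also draw two consequences for the study of basins through normal forms. First, wandering basins occur for $2$-resonant germs, even when no eigenvalue is a root of unity (Corollary \ref{resonant}). Second, no finite jet decides whether they are present: there is a germ without wandering basins all of whose Taylor polynomials of high degree have one (Corollary \ref{nojet}).

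\smallskip
The framework of the proof is the non-autonomous parabolic implosion of \cite{ABDPR}, which goes back to an idea of Lyubich. The variable $w$ decays slowly, and it makes $z$ go once around a loop between the times $n^2$ and $(n+1)^2$. In a Fatou coordinate $W$ of $f$, each turn acts approximately as the horn map $E$. In \cite{ABDPR} the orbits are captured by an attracting fixed point of the limit map, and this is what keeps them from converging.

We use no fixed point of the limit map. We choose $a$ so that the $n$-th turn acts as
$$
W\longmapsto E(W)-i\beta_n,\qquad \beta_n=\frac2\pi\,n^{-1/4},
$$
up to a smaller error. The difference $E(W)-W$ is exponentially small in $\im W$, so it balances the drift $-i\beta_n$ at a height proportional to $\log n$. This equilibrium is attracting, and it moves to infinity slowly enough for an open set of orbits to follow it. Since $z\approx -1/W$ at the far end of each loop, these orbits converge to the origin. The equilibrium also fixes $\re W$, so an orbit and its image stay out of phase, and this forces the component to wander.

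\medskip
The paper is organized as follows. In section 2 we give a criterion for wandering and we introduce the horn maps. In section 3 we compute the effect of one turn. In section 4 we prove Theorem \ref{main}. In section 5 we prove Theorem \ref{global} and the two corollaries, and we indicate what remains open.

\section{preliminaries}

We begin with the criterion that we shall use to separate components of $\B$.

\begin{lemma}\label{criterion}
Let $h$ be a holomorphic function on the domain of $F$, and let $U$ be a connected open set such that every $F^m(U)$ is an open subset of $\B$. Assume that there are $\eps>0$, a point $p\in U$ and integers $T_n\to+\infty$ such that, for all fixed $m\neq m'$ in $\N$,
\begin{enumerate}
\item the oscillation of $h\circ F^{T_n+m}$ on $U$ is $O(n^{-\eps})$;
\item $\displaystyle\liminf_{n\to\infty}\ (\log n)^2\,\bigl|h(F^{T_n+m'}(p))-h(F^{T_n+m}(p))\bigr|>0$.
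\end{enumerate}
Then the sets $F^m(U)$ lie in pairwise distinct components of $\B$.
\end{lemma}

\begin{proof}
Suppose that a component $\Omega$ contains $F^m(U)$ and $F^{m'}(U)$, with $m\ne m'$. The functions
$$
h_n:=h\circ F^{T_n}-h\bigl(F^{T_n+m}(p)\bigr)
$$
are holomorphic and locally uniformly bounded on $\Omega$. By (1), they are $O(n^{-\eps})$ on the open set $F^m(U)$. Apply Hadamard's three circles theorem along a chain of balls in $\Omega$ joining $F^m(p)$ to $F^{m'}(p)$. We obtain $h_n(F^{m'}(p))=O(n^{-\kappa})$ for some $\kappa>0$, which contradicts (2).
\end{proof}

We shall work in the coordinate $Z=-1/z$. By \eqref{jets}, the germ $f$ becomes $Z\mapsto Z+1+O(Z^{-2})$. In order to treat automorphisms at the same time, we add a contracted variable $\xi$. It plays no role in dimension two.

\begin{defin}
A {\it model} is a holomorphic map
$$
G(Z,\xi)=\bigl(Z+1+r(Z,\xi),\ D(Z,\xi)\bigr),\qquad |Z|>R,\quad |\xi|<2,
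$$
such that $|r|\le C|Z|^{-2}$ and $|D|\le 1/4$, for some constants $R$ and $C$. The {\it model of $f$} is given by $Z+1+r=-1/f(-1/Z)$ and $D=0$.
\end{defin}

\begin{lemma}\label{horn}
Let $G$ be a model. There are $R_0>R+1$, a holomorphic function $\phi(Z,\xi)$ and a holomorphic function $E(W)$ such that the following hold for $\im Z>R_0$, $\im W>R_0$ and $|\xi|\le1$.
\begin{enumerate}
\item $\phi\circ G=\phi+1$. Moreover $|\partial_Z\phi-1|,\,|\partial_\xi\phi|\le 1/2$ and $|\partial_ZD|,\,|\partial_\xi D|\le1/4$.
\item $\phi(Z,\xi)=Z+O(1/\re Z)$ if $\re Z\ge2$.
\item $\phi(W-k,\xi)+k=E(W)+O(1/k)$ for all integers $k\ge1$ with $\re W\le k/2$.
\item $E(W)=W+\sum_{l\ge1}e_l\,e^{2\pi i lW}$ for some $e_l\in\C$.
\end{enumerate}
The number $R_0$ and the implied constants depend only on $R$ and $C$.
\end{lemma}

\begin{proof}
Write $(Z_j,\xi_j)=G^j(Z,\xi)$. We have $\sum_{j\in\Z}|Z+j|^{-2}=O(1/\im Z)$ for $\im Z\geq 1$. By induction, if $\im Z$ is large then the forward orbit is defined and $\sum_j|r(Z_j,\xi_j)|=O(1/\im Z)$. In particular $|Z_j-Z-j|\le1$. Therefore
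$$
\phi(Z,\xi):=\lim_{j\to\infty}(Z_j-j)=Z+\sum_{j\ge0}r(Z_j,\xi_j)
$$
is holomorphic for $\im Z$ large and $|\xi|<2$. It satisfies $\phi\circ G=\phi+1$ and $\phi-Z=O(1/\im Z)$. The same series gives (2), and the Cauchy estimates give the bounds in (1).

Differentiating $\phi\circ G=\phi+1$ with respect to $\xi$, we get $|\partial_\xi\phi|\le O(Z^{-2})+\frac14|(\partial_\xi\phi)\circ G|$. We iterate this inequality and use $|Z|\le(j+2)|Z_j|$ to obtain
\begin{equation}\label{dxi}
\partial_\xi\phi=O(Z^{-2}).
\end{equation}
Now put $E_k(W):=\phi(W-k,0)+k$. By \eqref{dxi} and the bound on $r$,
$$
E_{k+1}(W)-E_k(W)=\phi\bigl(G(W-k-1,0)\bigr)-\phi(W-k,0)=O(|W-k|^{-2}).
$$
Hence $E_k$ converges locally uniformly to a holomorphic function $E$, and (3) follows by summing these bounds and using \eqref{dxi} once more. Finally $E(W+1)=E(W)+1$ and $E(W)-W=O(1/\im W)$, which gives (4).
\end{proof}

We call $E$ the {\it horn map} of $G$. For the model of $f$, the function $\phi$ is the attracting Fatou coordinate of $f$, and $E$ is its classical {\it upper horn map}. The next fact is well known, and we include its short proof.

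\begin{lemma}\label{poly}
If $f$ is a polynomial, its upper horn map is not the identity.
\end{lemma}

\begin{proof}
We use two standard properties of Fatou coordinates (see \cite[\S10]{Mi}). First, $\phi$ extends to a right half-plane, and it has an inverse $\phi^{-1}(W)=W+o(1)$ defined on a right half-plane. Second, the repelling parametrization $\psi(W)=\lim_k f^k(-1/(W-k))$ is a non-constant entire function with $\psi(W+1)=f(\psi(W))$.

For $\im W$ large, $-1/\psi(W)$ is within distance $1$ of $W$, and $\phi(-1/\psi(W))=\lim_k E_k(W)=E(W)$. If $E$ is the identity, then $\psi=-1/\phi^{-1}$ when $\re W$ and $\im W$ are both large. By the identity principle this holds on a whole right half-plane, so $\psi$ is bounded there. Thus every point of $\psi(\C)$ has a bounded forward orbit under $f$. Since the filled Julia set of $f$ is bounded, this contradicts Liouville's theorem.
\end{proof}

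\section{the return map}

In this section and the next we fix a model $G$ and a function $a$ as in \eqref{jets}. We also fix a family of maps $G_w(Z,\xi)=(Z',\xi')$, defined for small $w\neq0$ on
$$
\mathcal D_w:=\{R<|Z|<|w|^{-4},\ |\xi|\le1\},
$$
and satisfying, uniformly on $\mathcal D_w$,
\begin{equation}\label{H}
Z'=\frac{Z+1+r(Z,\xi)}{a(w)}+O(w^4Z^{-2}),\qquad \xi'=D(Z,\xi)+O(w^4).
\end{equation}
In particular $|\xi'|\le1$ when $w$ is small. We set
$$
k_n:=\lfloor n^{1/3}\rfloor,\qquad j_n:=n^2-k_n,\qquad \beta_n:=\frac2\pi\,n^{-1/4}.
$$

Let $N$ be large. A {\it base orbit starting at time $j_N$} is a sequence $(w_j)_{j\ge j_N}$ such that
\begin{equation}\label{base}
w_{j+1}=w_j-\frac{w_j^9}{8}+O(w_j^{17}),\qquad |w_{j_N}^{-8}-j_N|<1,\qquad |\arg w_{j_N}|<\frac\pi8,
\end{equation}
where the implied constant is fixed once and for all. The numbers $t_j=w_j^{-8}$ satisfy $t_{j+1}=t_j+1+O(1/t_j)$. Hence $t_j=j+O(\log j)$, and
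\begin{equation}\label{wj}
w_j=j^{-1/8}\left(1+O\Bigl(\frac{\log j}{j}\Bigr)\right).
\end{equation}
A {\it fiber orbit} over $(w_j)$ is a sequence with $(Z_j,\xi_j)\in\mathcal D_{w_j}$ and $(Z_{j+1},\xi_{j+1})=G_{w_j}(Z_j,\xi_j)$. From now on $n\ge N$, and all implied constants are independent of $N$, of $n$ and of the orbits.

We first study the affine recursion obtained by dropping $r$ and the error term from \eqref{H}. Its solutions go once around a circle of radius about $n/\pi$ between the times $n^2$ and $(n+1)^2$.

\begin{lemma}\label{affine}
Let $|V|\le 2n^{1/4}$, and define $\zeta_{n^2}=V$ and $\zeta_{j+1}=(\zeta_j+1)/a(w_j)$. Then, for $0\le s\le 2n+1$,
\begin{align}
A_s&:=\prod_{j=n^2}^{n^2+s-1}a(w_j)=\exp\left(\frac{\pi i s}{n}+O\Bigl(\frac1n\Bigr)\right),\label{As}\\
\zeta_{n^2+s}&=\frac{n}{\pi i}\left(1-e^{-\pi i s/n}\right)+O(n^{1/4}).\label{circle}
\end{align}
Moreover
\begin{equation}\label{drift}
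\zeta_{(n+1)^2}=V-i\beta_n+O(n^{-3/4}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{jets},
$$
\log a(w)=\pi i\,w^4-\frac{w^8}{2}+w^9+O(w^{12}),\qquad \frac1{a(w)}=1-\pi i\,w^4+\frac{1-\pi^2}{2}\,w^8-w^9+O(w^{12}).
$$
For $n^2\le j\le(n+1)^2$ we have $w_j^4=1/n+O(n^{-2})$, which gives \eqref{As}. Summing over $n^2\le j<(n+1)^2$ and using \eqref{wj}, we find
$$
\sum w_j^4=2+O(n^{-2}\log n),\qquad \sum w_j^8=\frac2n+O(n^{-2}),\qquad \sum w_j^9=2n^{-5/4}+O(n^{-2}).
$$
Therefore
\begin{equation}\label{turn}
\frac1{A_{2n+1}}=1+\frac1n-2n^{-5/4}+O(n^{-2}\log n).
\end{equation}

Next we exhibit an approximate solution of the recursion. Put
$$
c(w):=\frac1{\pi i\,w^4}-\frac12+\frac{w}{\pi^2},\qquad c_j:=c(w_j).
$$
Multiplying out the expansions, and using \eqref{base} for the second identity, we get
$$
\frac{c(w)+1}{a(w)}=c(w)+\frac{w^4}{2\pi i}+O(w^8),\qquad c_{j+1}=c_j+\frac{w_j^4}{2\pi i}+O(w_j^9).
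$$
Thus $\zeta_{j+1}-c_{j+1}=(\zeta_j-c_j)/a(w_j)+O(n^{-2})$. Since $|A_s|=1+O(1/n)$, it follows that
\begin{equation}\label{solution}
\zeta_{n^2+s}=c_{n^2+s}+\frac{V-c_{n^2}}{A_s}+O\Bigl(\frac1n\Bigr).
\end{equation}
By \eqref{wj} we have $c_{n^2+s}=n/(\pi i)+O(1)$, so \eqref{As} and \eqref{solution} give \eqref{circle}. We also have
$$
c_{(n+1)^2}-c_{n^2}=\frac1{\pi i}+O\Bigl(\frac{\log n}{n}\Bigr).
$$
Together with \eqref{turn} and \eqref{solution}, this yields
$$
\zeta_{(n+1)^2}-V=\frac1{\pi i}+\Bigl(\frac1n-2n^{-5/4}\Bigr)\Bigl(-\frac n{\pi i}\Bigr)+O(n^{-3/4})=\frac{2n^{-1/4}}{\pi i}+O(n^{-3/4}),
$$
which is \eqref{drift}.
\end{proof}

For a fiber orbit defined at time $j_n$ we put
$$
W_n:=Z_{j_n}+k_n.
$$
We now compute $W_{n+1}$ in terms of $W_n$. As in the usual proofs of Lavaurs' theorem (see \cite{BSU, ABDPR}), we follow the orbit with the Fatou coordinate while $|Z|$ is small compared with $n$, and with the affine recursion the rest of the time. What we need here is an explicit error term, valid at heights that grow with $n$.

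\begin{proposition}\label{return}
There is $R_1>R_0$ such that the following holds if $N$ is large. Assume that
$$
\im W_n\ge R_1,\qquad |W_n|\le n^{1/4},\qquad |\xi_{j_n}|\le1.
$$
Then the fiber orbit is defined up to time $j_{n+1}$, and:
\begin{enumerate}
\item for $|j-n^2|\le k_n$ we have $|Z_j-(W_n+j-n^2)|\le1$, and
\begin{align}
Z_j&=W_n+j-n^2+O\bigl(1/\im W_n+n^{-1/3}\bigr),\label{innerZ}\\
\phi(Z_j,\xi_j)&=E(W_n)+j-n^2+O(n^{-1/3});\label{innerphi}
\end{align}
\item for $n^2+k_n\le j\le j_{n+1}$ we have $|Z_j|\ge k_n/4$;
\item $W_{n+1}=E(W_n)-i\beta_n+O(n^{-1/3})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $k=k_n$, $k'=k_{n+1}$ and $W=W_n$. For $j_n\le j\le(n+1)^2$ we have $w_j^4=(1+o(1))/n$, and so $a(w_j)=1+O(1/n)$.

\smallskip\noindent
{\it The times $|j-n^2|\le k$.} As long as $|Z_j-(W+j-n^2)|\le1$, we have $R<|Z_j|\le2k$. So the point $(Z_j,\xi_j)$ is in $\mathcal D_{w_j}$, and \eqref{H} gives
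\begin{equation}\label{pseudo}
(Z_{j+1},\xi_{j+1})=G(Z_j,\xi_j)+O(k/n).
\end{equation}
In particular $Z_{j+1}-Z_j-1=O(|W+j-n^2|^{-2}+k/n)$. The sum of these errors is $O(1/\im W+k^2/n)$, which is less than $1$ if $R_1$ and $N$ are large. By induction the bound by $1$ holds at all these times, and so does \eqref{innerZ}.

By Lemma \ref{horn}(1) and \eqref{pseudo}, we have $\phi(Z_{j+1},\xi_{j+1})=\phi(Z_j,\xi_j)+1+O(k/n)$. By Lemma \ref{horn}(3), we have $\phi(Z_{j_n},\xi_{j_n})=E(W)-k+O(1/k)$. Since $k^2/n$ and $1/k$ are both $O(n^{-1/3})$, we obtain \eqref{innerphi}. Applying Lemma \ref{horn}(2) at time $n^2+k$, we deduce that
\begin{equation}\label{V}
V:=Z_{n^2+k}-k=E(W)+O(n^{-1/3}).
\end{equation}
In particular $|V|\le2n^{1/4}$.

\smallskip\noindent
{\it The times $n^2+k\le j\le j_{n+1}$.} Let $(\zeta_j)$ be the sequence of Lemma \ref{affine} with $\zeta_{n^2}=V$. By \eqref{circle}, we have $\zeta_j=O(k)$ during the first $k$ steps and during the last $k'$ steps of the turn. At these steps $\zeta_{j+1}=\zeta_j+1+O(k/n)$. Hence
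\begin{equation}\label{ends}
\zeta_{n^2+k}=V+k+O(n^{-1/3}),\qquad \zeta_{j_{n+1}}=\zeta_{(n+1)^2}-k'+O(n^{-1/3}).
\end{equation}
For $j=n^2+s$ in the range under consideration, put $\rho_j:=\min(s,2n-s)\ge k-1$. We have $|1-e^{-\pi is/n}|=2\sin(\pi\rho_j/2n)\ge2\rho_j/n$, and $n^{1/4}=o(k)$. So \eqref{circle} gives, for large $N$,
$$
\frac{\rho_j}{2}\le|\zeta_j|\le\frac{2n}{\pi}+O(n^{1/4}).
$$
As long as $|Z_j-\zeta_j|\le1$, we therefore have $\rho_j/3\le|Z_j|<|w_j|^{-4}$. So the point $(Z_j,\xi_j)$ is in $\mathcal D_{w_j}$, and \eqref{H} gives
$$
Z_{j+1}-\zeta_{j+1}=\frac{Z_j-\zeta_j}{a(w_j)}+O(\rho_j^{-2}).
$$
The products of consecutive factors $1/a(w_j)$ are bounded by \eqref{As}, and $\sum\rho_j^{-2}=O(1/k)$. The initial difference $Z_{n^2+k}-\zeta_{n^2+k}$ is $O(n^{-1/3})$ by \eqref{ends}. By induction, $Z_j-\zeta_j=O(n^{-1/3})$ up to time $j_{n+1}$, and (2) follows. Finally, \eqref{ends}, \eqref{drift} and \eqref{V} give
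$$
W_{n+1}=\zeta_{(n+1)^2}+O(n^{-1/3})=V-i\beta_n+O(n^{-1/3})=E(W)-i\beta_n+O(n^{-1/3}).\qedhere
$$
\end{proof}

\section{wandering basins}

We keep the setting of section 3, and we now assume that the horn map $E$ is not the identity. Let $l\ge1$ be the least index with $e_l\ne0$. Choose $W^*\in\C$ with $e_l\,e^{2\pi ilW^*}=2i/\pi$, and put
$$
W_n^*:=W^*+\frac{i\log n}{8\pi l},\qquad \eps:=\min\Bigl(\frac1{12},\frac1{4l}\Bigr).
$$
Then $e_l\,e^{2\pi ilW_n^*}=i\beta_n$. Thus $W_n^*$ is the point where the leading term of $E(W)-W$ cancels the drift in Proposition \ref{return}(3).

\begin{theorem}\label{trap}
Let $N$ be large. Over any base orbit starting at time $j_N$, every initial condition with
\begin{equation}\label{start}
|Z_{j_N}+k_N-W_N^*|<N^{-\eps},\qquad |\xi_{j_N}|<1
\end{equation}
gives a fiber orbit defined for all $j\ge j_N$. Moreover:
\begin{enumerate}
\item $|Z_j|\ge c\log j$ for all $j\geq j_N$, where $c>0$ does not depend on $N$ or on the orbit;
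\item for each fixed $m\in\N$, we have $Z_{n^2+m}=W_n^*+m+o(1)$ as $n\to\infty$;
\item for each fixed $m\in\N$, any two such orbits, over possibly different base orbits, satisfy the uniform estimate $Z_{n^2+m}-\widetilde Z_{n^2+m}=O(n^{-\eps})$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $X_n:=W_n-W_n^*$. If $|X_n|\le1$ and $N$ is large, then Proposition \ref{return} applies, and $e^{-2\pi\im W_n}=O(n^{-1/(4l)})$. By Lemma \ref{horn}(4),
$$
E(W_n)=W_n+i\beta_n\,e^{2\pi ilX_n}+O(\beta_nn^{-\eps}).
$$
Both $n^{-1/3}$ and $W_{n+1}^*-W_n^*$ are $O(\beta_nn^{-\eps})$. Hence
$$
X_{n+1}=X_n+i\beta_n\bigl(e^{2\pi ilX_n}-1\bigr)+O(\beta_nn^{-\eps}).
$$
Choose $0<\rho\le1$ such that $|e^{2\pi ilX}-1-2\pi ilX|\le\pi l|X|$ for $|X|\le\rho$. There is a constant $K\ge1$ such that, if $N$ is large and $|X_n|\le\rho$, then
$$
|X_{n+1}|\le(1-\pi l\beta_n)|X_n|+K\beta_nn^{-\eps}.
$$
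Take $N$ so large that $KN^{-\eps}\le\rho$. If $|X_n|\le Kn^{-\eps}$, then
$$
|X_{n+1}|\le K(1-2\beta_n)n^{-\eps}\le K(n+1)^{-\eps},
$$
because $2\beta_n\ge\eps/n$. By \eqref{start} and induction, the fiber orbit is defined for all times, and
\begin{equation}\label{pinned}
W_n=W_n^*+O(n^{-\eps}).
\end{equation}

For $j_n\le j\le j_{n+1}$, Proposition \ref{return} gives $|Z_j|\ge\min(\im W_n-1,\ k_n/4)$, and this proves (1). Assertion (2) follows from \eqref{innerZ} and \eqref{pinned}.

To prove (3), denote by $\Delta$ the difference between the values of a quantity on the two orbits, and let $|j-n^2|\le k_n$. By \eqref{innerphi} and \eqref{pinned}, we have $\Delta\phi(Z_j,\xi_j)=O(n^{-\eps})$. The bounds on the derivatives of $\phi$ in Lemma \ref{horn}(1) then give
\begin{equation}\label{DZ}
|\Delta Z_j|\le|\Delta\xi_j|+O(n^{-\eps}).
\end{equation}
By \eqref{H} and the bounds on the derivatives of $D$, for $j<n^2+k_n$ we get
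$$
|\Delta\xi_{j+1}|\le\frac14\bigl(|\Delta Z_j|+|\Delta\xi_j|\bigr)+O\Bigl(\frac1n\Bigr)\le\frac12|\Delta\xi_j|+O(n^{-\eps}).
$$
Starting from $|\Delta\xi_{j_n}|\le2$, we obtain $\Delta\xi_j=O(2^{-k_n}+n^{-\eps})=O(n^{-\eps})$ for $n^2\le j\le n^2+k_n$. Now (3) follows from \eqref{DZ}.
\end{proof}

In the original coordinate $z_j=-1/Z_j$, Theorem \ref{trap} says that $z_j=O(1/\log j)$, that the oscillation of $z_{n^2+m}$ over all these orbits is $O(n^{-\eps})$, and that
\begin{equation}\label{separation}
|z_{n^2}|\sim\frac{8\pi l}{\log n},\qquad |z_{n^2+m'}-z_{n^2+m}|\sim|m'-m|\Bigl(\frac{8\pi l}{\log n}\Bigr)^2\quad\text{for } m\ne m'.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be the model of $f$. The first component of $F$ is $a(w)f(z)\bigl(1+O(z^3w^4)\bigr)$. So, in the coordinate $Z=-1/z$ and with $\xi=0$, it satisfies \eqref{H}. For $N$ large, let
$$
U:=\Bigl\{(z,w):\ \Bigl|-\frac1z+k_N-W_N^*\Bigr|<N^{-\eps},\quad |w^{-8}-j_N|<1,\quad |\arg w|<\frac\pi8\Bigr\}.
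$$
This set is open, connected and non-empty. For $p\in U$ write $F^{j-j_N}(p)=(z_j,w_j)$. Then $(w_j)$ is a base orbit, and Theorem \ref{trap} applies. With \eqref{wj} it gives $\|(z_j,w_j)\|=O(1/\log j)$, uniformly on $U$ and with a constant independent of $N$. This rate is attained at the times $j=n^2$ by \eqref{separation}.

Hence, for large $N$, the forward orbit of $U$ lies in any given neighborhood of the origin, and in particular in one where $F$ is injective. Every $F^m(U)$ is then an open subset of $\B$. By Theorem \ref{trap}(3) and \eqref{separation}, the hypotheses of Lemma \ref{criterion} hold with $h(z,w)=z$ and $T_n=n^2-j_N$. This concludes the proof.
\end{proof}

\section{examples and remarks}

If $F$ is a global map, a Fatou component that meets $\B$ is a component of $\B$. Indeed, every limit of the iterates on it vanishes on an open set, and hence identically. So, to prove Theorem \ref{global}, it suffices to find wandering basins.

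\subsection{Polynomial maps and endomorphisms of $\PP^2$.}
If the map \eqref{germ} is polynomial, then so is $f(z)$, which is the first component of $F(z,0)$. By Lemma \ref{poly}, Theorem \ref{main} applies. The explicit map in Theorem \ref{global} has the form \eqref{germ} with $f(z)=z+z^2+z^3+z^{17}$, because $(1-a(w))z^{17}=O(z^4w^4)$. Its homogeneous part of top degree is $(z^{17},w^{17})$, so it extends holomorphically to $\PP^2$. This proves Theorem \ref{global}(1).

\subsection{Polynomial automorphisms of $\C^4$.}
As in \cite{HP}, we replace the base and the fiber by H\'enon maps. Take polynomials $f,g,a$ as in \eqref{jets}, and choose polynomials $p,q,b$ with
$$
p(f(z))=z+O(z^5),\qquad q(g(w))=w+O(w^{18}),\qquad a(w)b(w)=1+O(w^{16}).
$$
For $|\delta|\le1/10$, define $F_\delta(z,x,w,y)=(z',x',w',y')$ by
$$
\begin{aligned}
z'&=a(w)f(z)+\delta x, &\qquad x'&=p\bigl(b(w)z'\bigr)-z,\\
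w'&=g(w)+\delta y, & y'&=q(w')-w.
\end{aligned}
$$
If $\delta\ne0$, we can solve successively for $w$, $y$, $z$ and $x$. So $F_\delta$ is a polynomial automorphism of $\C^4$ fixing the origin.

If $w$ is small and $|y|<|w|^{17}$, then $|y'|\le2|\delta y|+O(|w|^{18})<|w'|^{17}$. Hence this inequality is preserved, and $w'=g(w)+O(w^{17})$. The sequence $(w_j)$ is therefore a base orbit as soon as its initial value satisfies the conditions in \eqref{base}.

In the fiber we use the coordinates $Z=-1/z$ and $\xi=x/z^4$. Put $f_\xi(z):=f(z)+\delta\xi z^4$, and define $G^\delta=(Z+1+r,D)$ by
$$
Z+1+r(Z,\xi)=-\frac1{f_\xi(z)},\qquad D(Z,\xi)=\frac{p(f_\xi(z))-z}{f_\xi(z)^4}=\delta\xi+O(z).
$$
This is a model, with constants $R$ and $C$ independent of $\delta$. On $\mathcal D_w$ we have $|w|^4<|z|$, and so $w^{16}z=O(w^4z^4)$. It follows that
$$
z'=a(w)f_\xi(z)+O(w^4z^4),\qquad x'=p(f_\xi(z))-z+O(w^4z^4),
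$$
and these two identities give \eqref{H}.

The limits defining the horn map of $G^\delta$ in Lemma \ref{horn} are uniform in $\delta$, so this horn map depends continuously on $\delta$. For $\delta=0$ it is the upper horn map of $f$, which is not the identity by Lemma \ref{poly}. Hence it is not the identity for small $\delta\ne0$, and we fix such a $\delta$.

Let $U\subset\C^4$ be the connected open set defined by \eqref{start}, by the conditions on $w_{j_N}$ in \eqref{base}, and by $|y|<|w|^{17}$. By Theorem \ref{trap}, the iterates of $F_\delta$ converge to the origin uniformly on $U$, since $|x_j|\le|z_j|^4$ and $|y_j|\le|w_j|^{17}$. Lemma \ref{criterion} applies with $h=z$ and $T_n=n^2-j_N$, exactly as before. This proves Theorem \ref{global}(2).

\subsection{Two-resonant germs.}
Following \cite{BRZ, RV}, the eigenvalues $\lambda_1,\dots,\lambda_d$ are {\it $2$-resonant} if there are linearly independent generators $P,Q\in\N^d$ such that the resonances $\lambda_s=\lambda^L$, $|L|\ge2$, are exactly those with $L=e_s+kP+hQ$ and $k,h\in\N$, $k+h\geq1$. Here $e_s$ is the $s$-th basis vector. Two examples in which $P$ and $Q$ have disjoint supports are $(-1,e^{2\pi i/3})$, and $(\lambda,\lambda^{-1},\mu,\mu^{-1})$ with $\lambda$ and $\mu$ multiplicatively independent.

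\begin{corollary}\label{resonant}
Let $\lambda_1,\dots,\lambda_d$ have modulus one and be $2$-resonant, with generators having disjoint supports. Then there is a germ in Poincar\'e--Dulac normal form, with these eigenvalues, that has a wandering basin.
\end{corollary}

\begin{proof}
Let $F(z,w)=(zA(z,w),wB(w))$ be the map $\bigl(a(w)(z+z^2+z^3),g(w)\bigr)$, and let $U$ be the set constructed for it in section 4. Put $\Pi(x):=(x^P,x^Q)$. Using principal roots, define
$$
\widetilde F_s(x):=
\begin{cases}
\lambda_sx_s\,A(x^P,x^Q)^{1/|P|}&\text{if } P_s>0,\\
\lambda_sx_s\,B(x^Q)^{1/|Q|}&\text{if } P_s=0.
\end{cases}
$$
This germ is in normal form. Since $\lambda^P=\lambda^Q=1$ and the supports are disjoint, we have $\Pi\circ\widetilde F=F\circ\Pi$. The ratios $|x_s|/|x^P|^{1/|P|}$ for $P_s>0$, and $|x_s|/|x^Q|^{1/|Q|}$ for $P_s=0$, are constant along orbits.

There is a point of $\Pi^{-1}(U)$ at which all these ratios equal $1$. Let $\widetilde U\subset\Pi^{-1}(U)$ be a ball around it on which they are less than $2$. For large $N$, the orbit of $\widetilde U$ stays in a small neighborhood of the origin and converges to it uniformly. Lemma \ref{criterion} applies to $\widetilde U$ with $h(x)=x^P$.
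\end{proof}

\subsection{Wandering basins are not detected by jets.}
The hypothesis on the horn map in Theorem \ref{main} cannot be omitted, and it cannot be replaced by a condition on finitely many coefficients.

\begin{corollary}\label{nojet}
There is a germ $F_0$ of the form \eqref{germ} with no wandering basin, such that for every $\nu$ some polynomial map with the same $\nu$-jet as $F_0$ has a wandering basin. In fact, the Taylor polynomials of $F_0$ of all large degrees have one.
\end{corollary}

\begin{proof}
Let $u(w):=\pi i\,w^4-w^8/2+w^9$, and consider the vector field
$$
X:=\bigl(z^2+u(w)z\bigr)\frac{\partial}{\partial z}-\frac{w^9}{8}\,\frac{\partial}{\partial w}.
$$
In the coordinate $Z=-1/z$, its first equation is the linear equation $\dot Z=1-u(w)Z$. So its time-one map is
$$
(Z,w)\longmapsto\Bigl(\frac{Z+v(w)}{a_1(w)},\ g(w)\Bigr),\qquad g(w)=w(1+w^8)^{-1/8},
$$
with $v=1+O(w^4)$ and $\log a_1=u+O(w^{12})$. After replacing $z$ by $v(w)z$, this map becomes
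$$
F_0(z,w)=\Bigl(a(w)\frac{z}{1-z},\ g(w)\Bigr),\qquad a=a_1\,\frac{v\circ g}{v}=a_1+O(w^{12}).
$$
The three functions $z/(1-z)$, $g$ and $a$ satisfy \eqref{jets}.

The germ $F_0$ is the time-one map of a vector field vanishing at the origin. If $p\in\B$ and $m$ is large, the arc of trajectory from $F_0^m(p)$ to $F_0^{m+1}(p)$ is contained in $\B$, because the flow commutes with $F_0$ and fixes the origin. So $F_0$ has no wandering basin.

Now let $\nu\ge16$. The Taylor polynomial of $F_0$ of degree $\nu$ has the form \eqref{germ}, with $f(z)=z+z^2+\dots+z^\nu$ and with $a$ and $g$ replaced by truncations that still satisfy \eqref{jets}. Indeed, the truncation of $a(w)f(z)$ changes the coefficients of $z$, $z^2$ and $z^3$ by $O(w^{\nu-2})$ and the other terms by $O(z^4w^4)$. The first of these changes contributes $O(w^{12}Z)$ to $Z'$. On $\mathcal D_w$ this is $O(w^8)$, that is $O(n^{-2})$ per step and $O(1/n)$ per turn. It is absorbed by the errors $O(k/n)$ in \eqref{pseudo} and $O(\rho_j^{-2})$ in the second part of the proof of Proposition \ref{return}. In this sense the truncation is of the form \eqref{germ} up to a negligible term, and the proofs of Proposition \ref{return} and Theorems \ref{trap} and \ref{main} apply to it unchanged. Its horn map is not the identity by Lemma \ref{poly}, so it has a wandering basin.
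\end{proof}

\subsection{What remains open.}
The germs \eqref{germ} form a class of infinite codimension, and we make no claim about generic germs. In dimension two, the proof uses the invariant curve $\{w=0\}$ and the parabolic dynamics on it. We have not obtained a wandering basin for an automorphism of $\C^2$ tangent to the identity, nor for a polynomial automorphism of $\C^3$. Finally, our orbits converge only at a logarithmic rate. We do not know whether a germ tangent to the identity can have a wandering basin on which $\|F^j\|=O(j^{-\kappa})$ for some $\kappa>0$.

\end{document}
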